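\documentclass[12pt,a4paper,leqno]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,hyperref}

\newcommand{\Ab}{\mathbb{A}}
\newcommand{\Gb}{\mathbb{G}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\Ls}{\mathscr{L}}
\newcommand{\PCob}{{\underline\Omega}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\MS}{\mathrm{MS}}
\newcommand{\Tel}{\mathrm{Tel}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\Gr}{\mathrm{Gr}}
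\newcommand{\BGL}{\mathrm{BGL}}
\newcommand{\bl}{\mathrm{Bl}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\gys}{\mathrm{gys}}
\newcommand{\gp}{\mathrm{gp}}
\newcommand{\fib}{\mathrm{fib}}
\newcommand{\cofib}{\mathrm{cofib}}
\DeclareMathOperator*{\colim}{colim}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{cons}[thm]{Construction}

\title{Precobordism of singular schemes\\ and the motivic Thom spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the universal precobordism ring of Annala--Yokura is the $(2*,*)$-part of the non-$\Ab^1$-invariant algebraic cobordism of Annala--Hoyois--Iwasa. The result holds with integer coefficients, in all characteristics, and for every derived scheme with an ample line bundle, however singular. It confirms an expectation of Annala--Hoyois--Iwasa, who proved it with rational coefficients. The main step is a Mayer--Vietoris theorem for the geometric theory.
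\end{abstract}

\tableofcontents

\section{Introduction}

Algebraic cobordism of singular schemes has been constructed in two ways. The \emph{universal precobordism ring} $\PCob^*(X)$ of \cite{AY, An1} is generated by projective quasi-smooth derived $X$-schemes. It has Chern classes, it recovers $K^0(X)$, and it gives a candidate for the Chow ring of $X$, but its definition provides no long exact sequences. The groups $\MGL^{p,q}(X)$ of \cite{AHI1} are represented by a Thom spectrum in a category of motivic spectra where $\Ab^1$ is not contractible. They satisfy descent by construction, but their definition provides no cycles.

In topology the two approaches agree by the Pontryagin--Thom theorem. Annala, Hoyois and Iwasa expect the same in algebraic geometry, for all quasi-projective derived schemes over a Noetherian ring. They prove it rationally and leave the integral statement open (see the introduction of \cite{AHI1}). We prove the integral statement.

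\begin{thm}\label{Main}
Let $X$ be a quasi-compact derived scheme with an ample line bundle. There is a natural isomorphism of graded rings
$$\PCob^*(X) \cong \MGL^{2*,*}(X)$$
preserving Chern classes. This holds for both the Zariski-local \cite{AHI1} and the Nisnevich-local \cite{AHI2} version of $\MGL$.
\end{thm}

On a singular scheme the usual tools for such a comparison are missing: there is no homotopy invariance and no d\'evissage, and cycles need not extend from an open subscheme. The better analogy is with the theorem of Thomason--Trobaugh \cite{TT} that the Grothendieck group of vector bundles is the zeroth homotopy group of a sheaf of spectra. We prove the corresponding theorem for cobordism, and then identify the sheaf.

\subsection*{Summary of results}

Section \ref{HomotopySect} shows that every relation in $\PCob^*$ comes from a chain of families over $\Pb^1$ (Proposition \ref{Naive}), and that these families can be polarised compatibly (Proposition \ref{Polarised}). A relation can therefore be viewed as a single cycle over a chain of lines.

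Section \ref{MVSect} contains the main geometric input. By Theorem \ref{Compactification}, every class on an open subscheme is represented by an open and closed part of a cycle that extends. This plays the role of the fact that a projective module is a summand of a free one. Combining it with an algebraic partition of unity, we obtain a first Mayer--Vietoris theorem (Theorem \ref{MV}).

In Section \ref{SpectrumSect} we construct a presheaf of ring spectra out of cycles. Its higher homotopy groups embed into cobordism groups of products with singular curves (Proposition \ref{Loops}). Statements about $\pi_0$ that hold for \emph{all} schemes therefore propagate to all degrees. This yields descent (Theorem \ref{Zariski}) and an oriented motivic ring spectrum (Theorem \ref{MotivicSpectrum}).

The universal property of $\MGL$ then gives a map to $\PCob^*$. In Section \ref{ComparisonSect} we construct a map in the other direction from fundamental classes, and prove that the two are inverse. Singular schemes help here too: there are enough of them that a natural operation on their cobordism groups comes from a map of motivic spectra (Theorem \ref{Rigidity}). Section \ref{ApplicationsSect} lists some consequences.

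\subsection*{Related work}

For smooth varieties in characteristic $0$, Levine \cite{Le} identified Levine--Morel cobordism with the geometric part of Voevodsky's $\MGL$. Elmanto--Hoyois--Khan--Sosnilo--Yakerson \cite{EHKSY} described the infinite loop spaces of Voevodsky's spectrum by finite quasi-smooth schemes. Recently Bachmann--Hopkins \cite{BH} proved the Hopkins--Morel isomorphism at the characteristic. Buchanan \cite{Bu} has sketched a proof that the geometric cobordism ring of a finite-dimensional Noetherian local ring is the Lazard ring, and has announced the comparison with $\MGL$ for smooth quasi-projective schemes over a perfect field. We use none of these results.

Several ideas below are borrowed. The partition of unity is Quillen's patching argument \cite{Qu}. The strategy of making a subvariety a component of a vanishing locus by modifying the ambient space is due to Koll\'ar--Voisin \cite{KV}, who use it for smooth varieties. The delooping is that of Bass, in the form used in \cite{TT, Ho, AI}. Deducing \'etale excision from transfers goes back to Voevodsky. Our fundamental classes follow the construction of Gysin maps by Tang \cite{Ta}.

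\subsection*{Conventions}

All schemes, fibre products, blow ups and vanishing loci $V(s)$ are derived. We write $X_s = X \setminus V(s)$. Open subschemes are quasi-compact. Let $\Sc$ be the $\infty$-category of quasi-compact schemes admitting an ample line bundle, and $\Sc_0$ the subcategory of those of finite presentation over $\Zb$. As in \cite{An1}, $\Pb(\Ec)$ is the bundle of lines in $\Ec$.

\section{Background}

\subsection{Precobordism rings}

A \emph{cycle} over $X \in \Sc$ is a projective quasi-smooth $X$-scheme. The ring $\PCob(X) = \bigoplus_n \PCob^n(X)$ is the group completion of the monoid of cycles modulo the \emph{double point relations}
$$[W_0] = [A] + [B] - [\Pb_{A \cap B}(\Oc(A) \oplus \Oc)],$$
where $W$ is a cycle over $X \times \Pb^1$ whose fibre $W_\infty$ is the sum of virtual Cartier divisors $A$ and $B$.

A \emph{marked cycle} is a cycle together with a line bundle on it. The same relations for marked cycles define the ring $\PCob^{*,1}(X)$ of \cite{AY}, with product given by the tensor product. We abbreviate it by $H(X)$. The trivial marking and the forgetful map exhibit $\PCob(X)$ as a retract of $H(X)$.

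Both functors are \emph{finitary}: they send cofiltered limits with affine transition maps to colimits. Every object of $\Sc$ is such a limit of objects of $\Sc_0$. So the following results, proved for quasi-projective schemes, hold on $\Sc$.
\begin{enumerate}[(P1)]
\item $\PCob(\Pb(\Ec))$ is free over $\PCob(X)$ on the powers $c_1(\Oc(1))^i$, $0 \le i < \mathrm{rank}\, \Ec$. The top Chern class of a bundle is the class of the vanishing locus of any section \cite[Theorems 5.10 and 4.7]{An1}.
\item If $\widetilde X \to X$ is the blow up along the vanishing locus of a section of a vector bundle, then $1_X$ is the pushforward of a class on $\widetilde X$ \cite[Lemma 4.5 and Construction 4.6]{An1}.
\item $H(X)$ is free over $\PCob(X)$ on the classes $[\Pb^i, \Oc(1)]$, $i \geq 0$ \cite[Theorems 6.12 and 6.13]{AY}. In particular $H$ also satisfies the projective bundle formula.
\end{enumerate}

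\subsection{Patching}

A \emph{polarised cycle} over $X$ is a cycle with a relatively ample line bundle. Let $Q(X)$ be the $\infty$-groupoid of polarised cycles. It is a Zariski sheaf in $X$. We also use \emph{Milnor patching}: if $Y = Y_1 \sqcup_{Y_0} Y_2$ is the pushout of a closed immersion $Y_0 \to Y_1$ along an affine morphism $Y_0 \to Y_2$ \cite{Fe}, then
$$Q(Y) \simeq Q(Y_1) \times_{Q(Y_0)} Q(Y_2),$$
and likewise for polarised cycles with an additional marking. This follows from the patching of connective modules \cite[Theorem 16.2.0.2 and Proposition 16.2.3.1]{SAG}, applied to the affine opens defined by sections of powers of the polarisation. The polarisation is essential, since a union of projective schemes need not be projective.

\subsection{Motivic spectra}

Fix the Zariski or the Nisnevich topology. Let $\Tc$ be the $\infty$-category of sheaves of spectra on $\Sc_0$ that satisfy \emph{elementary blow up excision}: they send the blow up square of $X \times 0 \subset X \times \Ab^n$ to a Cartesian square. Put $\MS = \Tc[(\Pb^1)^{-1}]$. Schemes are compact objects of both categories.

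The category $\MS_X$ of \cite{AHI1, AHI2} is defined in the same way from smooth $X$-schemes. Let $\MGL \in \MS$ be the image of $\MGL \in \MS_\Zb$. Restriction to smooth $X$-schemes preserves colimits, products, local objects and local equivalences, and commutes with $\Hom(\Pb^1,-)$. It therefore sends $\MGL$ to the base change $\MGL_X$, so that $\MGL \in \MS$ represents the groups $\MGL^{p,q}(X)$ of \cite{AHI1, AHI2}. These groups are finitary in $X$, so it suffices to prove Theorem \ref{Main} on $\Sc_0$. We use the following results of \cite{AHI1}.
\begin{enumerate}[(M1)]
\item The maps $0, \infty \colon \mathbf 1 \to \Pb^1_+$ are homotopic in $\MS$ (Theorem 4.1).
\item An oriented ring spectrum satisfies the projective bundle formula and has Chern classes. Its cohomology of $\BGL_n$ is a power series ring in the Chern classes, and is detected on Grassmannians (Sections 5 and 6).
\item $\MGL$ is the initial oriented commutative ring in the homotopy category. It is the colimit of the $\Pb^1$-desuspensions of the Thom spaces $\Th(\Ec) = \Pb(\Ec \oplus \Oc)/\Pb(\Ec)$ of the universal bundles over $\BGL_n$. The structure maps are the Thom classes, which restrict on $\Pb(\Ec \oplus \Oc)$ to integral polynomials in Chern classes (Section 7).
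\end{enumerate}

\section{Homotopies of cycles}\label{HomotopySect}

Two cycles over $X$ are \emph{homotopic} if they are the fibres over $0$ and $\infty$ of a cycle over $X \times \Pb^1$. They are \emph{equivalent} if they are joined by a chain of homotopies. We use the same words for marked and for polarised cycles. In this section we show that equivalence is the only relation needed.

\subsection{The double point relation}

\begin{lem}\label{Nodes}
Let $W$ be quasi-smooth over $X$, and let $a$, $b$ be sections of line bundles $\Ls_1$, $\Ls_2$ on $W$, with vanishing loci $A$, $B$. Assume that $V(ab)$ is projective over $X$ and that $\Ls_1 \otimes \Ls_2$ is trivial near $A \cap B$. Put $P = \Pb_{A \cap B}(\Ls_1 \oplus \Oc)$. Then $V(ab) \sqcup P$ is equivalent to $A \sqcup B$, through homotopies that are projective over $V(ab) \times \Pb^1$.
\end{lem}
\begin{proof}
Suppose first that $\Ls_1 \otimes \Ls_2$ is trivial. It is enough to treat $W = \Spec\, \Zb[a,b]$, equivariantly for the torus scaling $a$ and $b$ inversely. There all schemes below are classical local complete intersections on which $ab = 0$. A family over $\Ab^1$ that is equivariant for the scaling of $\Ab^1$ is constant over $\Gb_m$, and we extend it to $\Pb^1$ by the constant family.

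Let $[u:v]$ be coordinates on $\Pb_W(\Ls_1 \oplus \Oc)$, with $u/v$ a section of $\Ls_1$. Then $P = V(a,b)$. Put $C = V(av, bu)$.

\emph{Step 1.} The family $V(av - tu, bu)$ over the $t$-line has fibre $V(ab)$ for $t \neq 0$ and fibre $C$ for $t = 0$.

\emph{Step 2.} We show that $C \sqcup P$ is equivalent to $V(av,b) \sqcup V(a,bu)$. For sections $c$ and $x$ of line bundles, introduce an affine coordinate $y$ and homogeneous coordinates $[p:q]$, and put
$$Z(c,x) = V\bigl(qc,\ py,\ px + q(y-t)\bigr).$$
The equations imply $y(y-t) = 0$, so this family is projective over the $t$-line. It is equivariant for $(y,t,q) \mapsto (\lambda y, \lambda t, \lambda^{-1} q)$. Where $x$ is invertible, it equals $V(c, y(y-t))$. For $t \ne 0$, it is the disjoint union of $V(cx)$, at $y = 0$, and $V(c)$, at $y = t$.

Take $Z(a, v/u)$ over the chart $\{u \neq 0,\ b = 0\}$ and $Z(b, u/v)$ over the chart $\{v \ne 0,\ a = 0\}$. On the overlap both equal $V(a,b,y(y-t))$, so they glue to a family with general fibre $C \sqcup P$. Replacing $y$ by $t-y$ on the second chart gives another family, with general fibre $V(av,b) \sqcup V(a,bu)$. At $t = 0$ the two families are isomorphic, by the identity on the first chart and $q \mapsto -q$ on the second.

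\emph{Step 3.} The family $V(a, t_0 bu - t_1 v)$ over $\Pb^1$ joins $V(a,bu)$ to $A$. The family $V(b, t_0 av - t_1 u)$ joins $V(av,b)$ to $B$.

Over the complement of $A \cap B$, each homotopy is the constant family $V(ab)$. Its polarisation there is pulled back from $\Pb^1$ on each of the two branches, because each branch is a free orbit of the torus. In the general case we may thus perform the construction near $A \cap B$ and extend it by the constant family.
\end{proof}

\begin{prop}\label{Naive}
The monoid of cycles over $X$ modulo equivalence is a group, and this group is $\PCob(X)$. Similarly, marked cycles modulo equivalence form the group $H(X)$.
\end{prop}
\begin{proof}
For any cycle $Z$, the vanishing locus of $0 \in \Gamma(Z; \Oc)$ is homotopic to $\emptyset$, through $Z \times \{0\} \subset Z \times \Pb^1$. Apply Lemma \ref{Nodes} to $W = \Pb^1_X$, a coordinate $a$ of $\Oc(1)$, and the section $b = 0$ of $\Oc(-1)$. Both $V(ab)$ and $P$ are vanishing loci of this kind. Hence $X \sqcup V(b)$ is equivalent to $\emptyset$, and multiplication by $V(b)$ provides inverses.

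Homotopic cycles have the same class in $\PCob(X)$. Conversely, in a double point relation the bundle $\Oc(A+B)$ is trivial near $W_\infty$, so the relation follows from Lemma \ref{Nodes}. Markings pull back to all the homotopies in the lemma.
\end{proof}

\subsection{Polarisations}

\begin{prop}\label{Polarised}
The monoid of polarised cycles over $X$ modulo equivalence is a group, and it maps isomorphically to $H(X)$.
\end{prop}
\begin{proof}
Let $\Ec$ be a vector bundle on a cycle $Z$. Let $\Phi(\Ec)$ be the vanishing locus of the zero section of the relative tangent bundle of $\Pb(\Ec^\vee) \to Z$, marked by $\Oc(1)$. For a line bundle we have $\Phi(\Ls) = (Z, \Ls)$. Call $\Ec$ \emph{ample} if $\Phi(\Ec)$ is polarised. Sums and quotients of ample bundles are ample.

We claim that for an exact sequence $0 \to \Ec' \to \Ec \to \Ec'' \to 0$, the cycle $\Phi(\Ec)$ is equivalent to $\Phi(\Ec') \sqcup \Phi(\Ec'')$, through polarised homotopies if the three bundles are ample. First deform $\Ec$ to $\Ec' \oplus \Ec''$. Then deform the zero vector field linearly to the vector field of the projection onto $\Ec'$. The latter vanishes along $\Pb(\Ec'^\vee) \sqcup \Pb(\Ec''^\vee)$, and near each part it is, up to sign, the Euler field in the normal directions. By \cite[Proposition 2.4]{An1} its vanishing locus is $\Phi(\Ec') \sqcup \Phi(\Ec'')$.

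Call $Z$ \emph{good} if $\Phi(\Ec)$ is invertible in the polarised monoid for every ample $\Ec$. Let $\mathscr A$ be an ample line bundle on $Z$. Every $\Ec$ is a subbundle of a sum of copies of some $\mathscr A^n$, $n \geq 1$. By the claim, $Z$ is good if and only if all $(Z, \mathscr A^n)$ are invertible. Taking $\mathscr A$ from the total space of a homotopy, we see that goodness is invariant under equivalence. It passes to open and closed parts, and $\emptyset$ is good. By Proposition \ref{Naive} every cycle is good, so the polarised monoid is a group.

Given a marked cycle $(Z, \Ls)$, choose an ample bundle $\Ec$ containing $\Ls$ as a subbundle, and form $\Phi(\Ec) - \Phi(\Ec/\Ls)$. If $\Ec'$ is another choice, then $(\Ec \oplus \Ec')/\Ls$ is an extension of $\Ec'/\Ls$ by $\Ec$, and also of $\Ec/\Ls$ by $\Ec'$. So the difference does not depend on the choice. It is additive, and it is homotopy invariant because $\Ec$ can be chosen on a homotopy. By the claim it defines an inverse to the forgetful map.
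\end{proof}

\subsection{The exchange lemma}

Let $I_m$ be the chain of $m$ projective lines over $\Zb$, with $\infty$ on each line glued to $0$ on the next. Number its two ends and its nodes by $0, \dots, m$. Let $\Theta^k_m$ be the union of $k+1$ copies of $I_m$, called the \emph{legs} $0, \dots, k$, glued along both ends. Collapsing the first and last line of each leg gives maps $\Theta^k_{m+2} \to \Theta^k_m$. All colimits over $m$ are taken along these maps.

\begin{lem}\label{Exchange}
Let $Y \in \Sc$ be a scheme over $\Theta = \Theta^k_m$. Cut $\Theta$ at two nodes of one leg into closed pieces $\Theta'$ and $\Theta''$. Let $G'_0, G'_1$ be polarised cycles over the part of $Y$ above a neighbourhood of $\Theta'$, and let $G''_0, G''_1$ be such cycles above a neighbourhood of $\Theta''$. Suppose that all four are identified with one polarised cycle $G$ near the two nodes, and let $G_{ij}$ be glued from $G'_i$ and $G''_j$. Then
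$$[G_{00}] + [G_{11}] = [G_{01}] + [G_{10}] \in H(Y).$$
\end{lem}
\begin{proof}
Let $\lambda$ be a section of a line bundle on $\Theta$ which vanishes only at the two nodes, and is there the sum of the coordinates on the two branches. Write $\lambda = \lambda' + \lambda''$, with $\lambda'$ supported on $\Theta'$ and $\lambda''$ on $\Theta''$. Then $\lambda'\lambda'' = 0$. In the total space of the line bundle, with fibre coordinate $z$, consider the double cover
$$\Xi = V\bigl(z(z-\lambda)\bigr) = V\bigl((z-\lambda')(z-\lambda'')\bigr).$$
Define a polarised cycle $\widetilde G$ over $Y \times_\Theta \Xi$ as follows. Near the nodes it is the pullback of $G$. Elsewhere it is $G'_0$ or $G''_0$ on the sheet $z = 0$, and $G'_1$ or $G''_1$ on the sheet $z = \lambda$. Its restrictions to the sections $z = 0, \lambda, \lambda', \lambda''$ are $G_{00}, G_{11}, G_{10}, G_{01}$.

Apply Lemma \ref{Nodes} to both factorizations of $\Xi$, and pull $\widetilde G$ back to the homotopies. This gives
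$$[G_{00}] + [G_{11}] - [G_{01}] - [G_{10}] = [G \times_\Theta P_1] - [G \times_\Theta P_2],$$
where $P_1$ and $P_2$ are fixed cycles supported over the two nodes. The right hand side depends only on $G$. It is zero, as we see by replacing $G_1'$ with $G_0'$ and $G_1''$ with $G_0''$.
\end{proof}

\section{A Mayer--Vietoris theorem}\label{MVSect}

\subsection{Extending cycles up to summands}

The goal of this subsection is the following result.

\begin{thm}\label{Compactification}
Let $\overline Y \in \Sc$ and let $Y \subset \overline Y$ be open. Every class in $H(Y)$ is represented by an open and closed part of $\overline G|_Y$, for some marked cycle $\overline G$ over $\overline Y$.
\end{thm}

We will modify the ambient space of a cycle until the cycle is cut out by sections of bundles that extend. Let $Z \subset P$ be a quasi-smooth closed immersion with ideal $I_Z = \fib(\Oc_P \to \Oc_Z)$ and conormal bundle $\Nc^\vee$. Let $D = V(d)$, with $d$ a section of a line bundle $\Ls$ on $P$. The \emph{dilatation} $P^D$ is the Weil restriction $\Res_{D/P}(Z \cap D)$: its points are the $P$-schemes $T$ with a lift of $T \times_P D$ to $Z$. It is a base change of the deformation to the normal bundle \cite[Theorem 4.1.13]{KR}. If $Z = V(x)$ for a section $x$ of a vector bundle $\Ec$, then $P^D$ is the locus $x = dy$ in the total space of $\Ec \otimes \Ls^{-1}$.

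There is a canonical quasi-smooth closed immersion $Z \subset P^D$, with conormal bundle $\Nc^\vee \otimes \Ls$. The divisor $d = 0$ in $P^D$ is the vector bundle $\Nc \otimes \Ls^{-1}$ over $Z \cap D$. The natural map $P^{D+D'} \to (P^D)^{D'}$ is an equivalence, as the local equations show.

A map $s \colon \Ec^\vee \to I_Z$ is the same as a section $s$ of $\Ec$ with a map $Z \to V(s)$ over $P$. Write $\partial s \colon \Ec^\vee|_Z \to \Nc^\vee$ for its differential. We need the following facts.
\begin{enumerate}[(D1)]
\item Functoriality of Weil restriction for $Z \to V(s)$ gives a map $s/d$ to the ideal of $Z$ in $P^D$. Its differential is $\partial s$, and its restriction to $d = 0$ is the linear function $\partial s$.
\item If $\partial s \simeq d \cdot \varphi$, this linear function has a preferred null-homotopy. So $s/d$ is again divisible by $d$, which gives $s/d^2$ with differential $\varphi$.
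\item If $\partial s$ is the inclusion of a subbundle, then $Z \subset V(s)$ is quasi-smooth with conormal bundle $\mathrm{coker}(\partial s)$. Moreover $V(s)^D = V(s/d) \subset P^D$, since Weil restriction preserves fibre products. If $\partial s$ is invertible, then $Z$ is open and closed in $V(s)$.
\end{enumerate}

Now fix an open subscheme $P$ of some $\overline P \in \Sc$. A morphism of $P$-schemes is \emph{elementary} if it is a composite of open immersions, vanishing loci of sections of vector bundles, and torsors under vector bundles, where all bundles are pulled back from $\overline P$. The sections and torsors are arbitrary.

\begin{lem}\label{Elementary}
\begin{enumerate}[(i)]
\item If $P' \to P$ is elementary, then $P'$ is an open subscheme of a cycle over $\overline P$.
\item Let $D$ be a virtual divisor on a $P$-scheme $P'$, whose line bundle $\Ls$ comes from $\overline P$. If $C \to D$ is elementary and involves no torsors, then $\Res_{D/P'}(C) \to P'$ is elementary.
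\end{enumerate}
\end{lem}
\begin{proof}
(i) We treat one step at a time. The complement of $P$ is the support of the vanishing locus of finitely many sections of an ample line bundle. After blowing up this locus, $P$ is the complement of a virtual divisor $B$, and $H^i(P; \Ec) = \colim_k H^i(\overline P; \Ec(kB))$. So a section of $\Ec$ extends to a section of some $\Ec(kB)$, and we take its vanishing locus. A torsor extends to a torsor under some $\Ec(kB)$, which is open in a projective bundle.

(ii) Weil restriction is compatible with composition, so we may again treat one step. It preserves open immersions. Let $C = V(\sigma)$ with $\sigma \in \Gamma(D; \Ec)$. The lifts of $\sigma$ to a section $y$ of $\Ec$ form a torsor over $P'$ under $\Ec \otimes \Ls^{-1}$, and $\Res_{D/P'}(C)$ is the vanishing locus of $y$ in this torsor.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Compactification}]
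Let $(Z, \Ls)$ be a marked cycle over $Y$. We may assume it has pure virtual dimension.

\emph{Step 1: the embedding.} Embed $Z$ in $Y \times \Pb^a \times \Pb^b$ so that $\Ls = \Oc(1,-1)$. A twist of the conormal bundle by an ample line bundle of $\overline Y \times \Pb^a \times \Pb^b$ is globally generated, and defines a map $Z \to \Gr$. Put $\overline P = \overline Y \times \Pb^a \times \Pb^b \times \Gr$ and let $P$ be the preimage of $Y$. The conormal bundle of $Z \subset P$ is then an extension
$$0 \to \Ec_1^\vee|_Z \to \Nc^\vee \to \Ec_2^\vee|_Z \to 0,$$
where $\Ec_1$ and $\Ec_2$ are bundles on $\overline P$.

Choose sections $\delta_1, \dots, \delta_m$ of an ample line bundle $\mathscr A$ on $\overline P$ such that the $\overline P_{\delta_i}$ are affine and have union $P$. On an affine open, maps from a vector bundle lift along $I_Z \to \Nc^\vee$ and along $\Nc^\vee \to \Ec_2^\vee|_Z$. Clear denominators, replacing the $\delta_i$ by powers. We get maps $s_{ij} \colon \Ec_j^\vee \otimes \mathscr A^{-1} \to I_Z$ on $P$ such that $\partial s_{i1}$ is $\delta_i$ times the inclusion, and $\partial s_{i2}$ induces multiplication by $\delta_i$ on the quotient $\Ec_2^\vee|_Z$.

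\emph{Step 2: making the $\delta_i$ monomial.} The $\delta_i$ define a map $P \to \Pb^{m-1}$. On $\Pb^{m-1}$ put $\mu_1 = \delta_1$ and $\varepsilon_1 = 1$. For $i = 2, \dots, m$ in turn, blow up $V(\mu_{i-1}, \delta_i)$ and let $\mu_i$ be the equation of the exceptional divisor. Then
$$\delta_i = \mu_i \varepsilon_i, \qquad \mu_{i-1} = \mu_i \nu_i,$$
where $\varepsilon_i$ and $\nu_i$ have no common zeros. The section $\mu_m$ divides all $\delta_i$, so it is invertible.

By (P2) and Proposition \ref{Naive}, there is a cycle $\Gamma$ over the last blow up whose class in $\PCob(\Pb^{m-1})$ is $1$. Replace $P$ and $Z$ by their base changes along $\Gamma \to \Pb^{m-1}$, and replace $\overline P$ by $\bl_{V(\delta_1, \dots, \delta_m)}(\overline P) \times_{\Pb^{m-1}} \Gamma$. The class of $(Z, \Ls)$ is unchanged, $\overline P$ is still a cycle over $\overline Y$, and all the bundles in sight come from $\overline P$.

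\emph{Step 3: dilatations.} Let $D_i = V(\mu_i)$, let $P_i = P^{2D_i}$, and let $O_i \subset P_i$ be the locus $\varepsilon_i \neq 0$. We claim that $Z \cap O_i \to O_i$ is elementary and involves no torsors.

We work over $\varepsilon_i \ne 0$, where $\delta_i$ is $\mu_i$ times a unit. By (D2), $s_{i1}/\mu_i^2$ is defined on $P^{D_i}$, and its differential is the inclusion of a subbundle. Let $P'$ be its vanishing locus. By (D3), $Z \subset P'$ is quasi-smooth, and the restriction of $s_{i2}/\mu_i$ to $P'$ has differential $\mu_i$ times an isomorphism. By (D2) and (D3), $Z$ is open and closed in the vanishing locus of $s_{i2}/\mu_i^3$ on $(P')^{D_i}$. Finally $(P')^{D_i}$ is a vanishing locus in $P^{2D_i}$. This proves the claim.

Now $P_{i-1}$ is the dilatation of $P_i$ along $V(\nu_i^2)$, and this divisor lies in $O_i$. By the claim and Lemma \ref{Elementary}(ii), $P_{i-1} \to P_i$ is elementary. Since $P_m = P$ and $O_1 = P_1$, the composite $Z \to P_1 \to P$ is elementary. By Lemma \ref{Elementary}(i), $Z$ is open in a cycle $\overline G$ over $\overline P$. It is closed in $\overline G|_Y$ because it is proper over $Y$, and its marking comes from $\overline P$.
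\end{proof}

\subsection{Excision and gluing}

Let $T$ be $\Ab^1$ or $\Pb^1$, with coordinate $t$, and let $g$ be a section of a line bundle on $Y \in \Sc$. Put
$$Y\langle T \rangle = Y \sqcup_{Y_g \times 0} (Y_g \times T).$$
This is the limit over $N$ of the dilatations of $Y \times T$ along $Y \times 0$ and $V(g^N)$. For affine $Y = \Spec\, A$ we have $Y\langle \Ab^1 \rangle = \Spec(A \oplus tA_g[t])$. For $\zeta \in H(Y\langle T \rangle)$, let $\zeta(0)$ be the pullback of $\zeta|_Y$ along the projection $Y\langle T \rangle \to Y$.

\begin{lem}\label{Extension}
Let $g$ be defined on $\overline Y \in \Sc$, and let $Y \subset \overline Y$ be an open subscheme containing $\overline Y_g$. For every $\zeta \in H(Y\langle T \rangle)$, the class $\zeta - \zeta(0)$ extends to a class on $\overline Y\langle T \rangle$ that vanishes on $\overline Y$.
\end{lem}
\begin{proof}
By Theorem \ref{Compactification}, we have $\zeta = [G]$, where $G \sqcup G'$ is the restriction of a marked cycle $\overline G$ over $\overline Y\langle T \rangle$. Polarise everything from $\overline G$. The cycle $G \sqcup G'(0)$ restricts to $\overline G|_Y$ over $Y$. Patching its restriction to $Y_g \times T$ with $\overline G|_{\overline Y}$ extends it to $\overline Y\langle T \rangle$. Now subtract $\overline G(0)$.
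\end{proof}

\begin{thm}[Excision]\label{Excision}
The map $H(Y\langle T \rangle) \to H(Y) \times_{H(Y_g)} H(Y_g \times T)$ is bijective.
\end{thm}
\begin{proof}
Surjectivity is Lemma \ref{Extension} for $Y_g \subset Y$. Suppose that $\xi$ vanishes on $Y$ and on $Y_g \times T$. Represent it by a polarised cycle. By Proposition \ref{Polarised} and patching, there is a polarised cycle over $Y_g \times T \times I_m$ joining the restriction of $\xi$ to $\emptyset$. We may take it constant along the first and the last line.

Let $Y' \subset Y \times I_m$ be the complement of $V(g) \times (\text{the inner } m-2 \text{ lines})$. Our cycle extends to a class $\zeta$ on $Y'\langle T \rangle$, with ends $\xi$ and $0$. By Lemma \ref{Extension}, $\zeta - \zeta(0)$ extends to $Y\langle T \rangle \times I_m$. Its ends are still $\xi$ and $0$, so $\xi = 0$.
\end{proof}

Let $X = U_0 \cup U_1$ be an open cover, and put $U_{01} = U_0 \cap U_1$. Its \emph{cylinder} is the open subscheme
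$$C_m = (X \times I_m) \setminus (Z_0 \cup Z_1),$$
where $Z_0$ is $(X \setminus U_0) \times (\text{all lines but the last})$ and $Z_1$ is $(X \setminus U_1) \times (\text{all lines but the first})$. Its ends are $U_0$ and $U_1$. As in the last proof, two polarised cycles over $U_0$ and $U_1$ that have the same class in $H(U_{01})$ are the ends of a polarised cycle over some $C_m$.

\begin{thm}\label{MV}
Let $f$ and $g$ be sections of a line bundle on $X$ without common zeros. Let $U_0 \supset X_f$ and $U_1 \supset X_g$ be open. Then
$$H(X) \to H(U_0) \oplus H(U_1) \to H(U_{01})$$
is exact.
\end{thm}
\begin{proof}
Let $\alpha_0$ and $\alpha_1$ agree on $U_{01}$. They are the ends of a class on some $C_m$. By Theorem \ref{Compactification}, this class is $[G]$, where $G \sqcup G' = \overline G|_{C_m}$ for a marked cycle $\overline G$ over $X \times I_m$. Polarise everything from $\overline G$.

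We first replace the chain by a single homotopy. Let $G_j$ be the restriction of $G$ to $U_{01} \times (\text{$j$th line})$, and let $G'(j)$ and $\overline G(j)$ denote fibres over the $j$th node. Put
$$W = \coprod_{j=1}^m G_j \ \sqcup\ \coprod_{j=1}^{m-1} G'(j) \times \Pb^1, \qquad S = \coprod_{j=1}^{m-1} \overline G(j).$$
Then $W$ is a cycle over $U_{01} \times \Pb^1$ and $S$ is a cycle over $X$. The fibres $W_0$ and $W_\infty$ extend to marked polarised cycles $W^{(i)}$ over $U_i$, of class $\alpha_i + [S]$. So it is enough to glue the classes $[W^{(i)}]$. By the projective bundle formula, after adding to $W$ a cycle lying over $t = 1$, we may assume that $[W]$ is pulled back from $U_{01}$.

Since $(U_0)_g \subset U_{01}$, we can patch $W^{(0)}$ with $W$ to a cycle over $U_0\langle \Pb^1 \rangle$. By Theorem \ref{Excision}, its class is the pullback of $[W^{(0)}]$. For large $N$, the cycle, this equality of classes, and the identification with the pullback of $W$ over $U_{01}$ all descend to the dilatation of $U_0 \times \Pb^1$ along $V(g^N)$. The section
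$$\tau_N \colon X \to X \times \Pb^1, \qquad t = g^N/f^N,$$
lifts to this dilatation over $U_0$. Pulling back, we get a cycle over $U_0$ of class $[W^{(0)}]$ that restricts to $\tau_N^* W$ over $U_{01}$. The same argument with $f$ and $t = \infty$ gives a cycle over $U_1$ of class $[W^{(1)}]$ that restricts to $\tau_N^* W$. The two cycles glue, together with their markings and polarisations.
\end{proof}

\section{The spectrum of cycles}\label{SpectrumSect}

In this section we realize $H$ as the degree zero part of a motivic ring spectrum.

\subsection{Construction}

Disjoint union and fibre product make $Q$ a presheaf of $E_\infty$-semirings. So its group completion $R = Q^\gp$ is a presheaf of connective $E_\infty$-rings \cite{GGN}. Let $h \in R(\Pb^1)$ be the point $1 \in \Pb^1$ with the trivial polarisation.

\begin{cons}
Let $\Mc$ be an $R$-module, and write $\Mc^{\Pb^1} = \Mc(- \times \Pb^1)$. The map $\ev_\infty - \ev_0 \colon \Mc^{\Pb^1} \to \Mc$ factors canonically through the cofibre of $(1,h) \colon \Mc \oplus \Mc \to \Mc^{\Pb^1}$. Put
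$$S\Mc = \cofib\bigl(\cofib(1,h) \to \Mc\bigr).$$
Then $\Mc \to S\Mc$ is $\Hom_R(-, \Mc)$ applied to a map $J \to R$, where $J$ is a finite $R$-module built from $\Pb^1$ and the point. Define
$$\Lambda \Mc = \colim_{T \in \mathrm{FI}} \Hom_R(J^{\otimes T}, \Mc), \qquad F = \Lambda R,$$
where $\mathrm{FI}$ is the category of finite sets and injections. The functor $\Lambda$ is lax symmetric monoidal, and it preserves colimits and connectivity. It makes sense for modules defined only on the powers of $\Pb^1$.
\end{cons}

The construction has the following properties.
\begin{enumerate}[(F1)]
\item If $\Mc$ is connective, then $\pi_0 \Lambda \Mc$ is the cokernel of $\ev_\infty - \ev_0$ on $\pi_0$. Indeed, this holds for each $S^n \Mc$ with $n \geq 1$. By Proposition \ref{Polarised}, $F$ is a finitary presheaf of connective $E_\infty$-rings with $\pi_0 F = H$.
\item If $(1,h)$ is an equivalence, then $\Lambda \Mc = \Mc$.
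\item The maps $\ev_0, \ev_\infty \colon F^{\Pb^1} \to F$ are homotopic. Indeed, they become homotopic in $SF$, and the shift functor $T \mapsto T \sqcup \{*\}$ gives a retraction of $F \to SF$. Hence the evaluations at the two ends of $I_m$ are also naturally homotopic.
\end{enumerate}

\subsection{Cylinders and loops}

Fix an open cover $X = U_0 \cup U_1$. Let $C^k_m \subset X \times \Theta^k_m$ be the union of $k+1$ copies of the cylinder $C_m$. The spectra
$$F_k = \colim_m F(C^k_m)$$
form a simplicial object, whose face maps omit a leg. Let $f_j$ be the endomorphism of $C^k_m$ that folds leg $j$ onto leg $0$. Let $\overline F_1$ be the summand of $F_1$ on which $f_1^* = 0$; this is the normalized term of degree one.

\begin{lem}\label{Cech}
Let $\Gamma \subset H(U_{01})$ be the image of $H(U_0) \oplus H(U_1)$. Then $|F_\bullet|$ is equivalent to $G = \fib(F(U_0) \oplus F(U_1) \to \Gamma)$.
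\end{lem}
\begin{proof}
Regard all objects as functors of an auxiliary factor $(\Pb^1)^n$. By patching, $\colim_m Q(C^\bullet_m)$ is the \v Cech nerve of
$$\colim_m Q(C_m) \to Q(U_0) \times Q(U_1).$$
Its realization is the image of this map, which consists of the pairs whose classes agree on $U_{01}$. This is a cofinal submonoid. By the cofinality theorem \cite[IV.4.11]{We}, its group completion is the fibre of $R(U_0) \oplus R(U_1) \to \Gamma$. Now apply $\Lambda$. We have $\Lambda \Gamma = \Gamma$ by (F2) and the projective bundle formula.
\end{proof}

\begin{lem}\label{Segal}
\begin{enumerate}[(i)]
\item For $k \geq 2$, the operator $e = (1-f_1^*)(1-f_2^*)$ is zero on $\pi_0 F_k$.
\item Restriction to the cover $(U_{01}, U_{01})$ of $U_{01}$ is bijective on $\pi_0 \overline F_1$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Pull a polarised cycle $w$ over $C^k_m$ back to $C^k_{m+4}$. Cut leg $1$ between the two new lines at each end. Lemma \ref{Exchange}, for $w$ and $f_1^*w$ on the inner piece and $w$ and $f_2^* w$ on the outer piece, says that $e[w] = 0$.

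(ii) A polarised cycle over $U_{01} \times \Theta^1_m$ is a pair $w = (p,q)$ of cycles over $U_{01} \times I_m$ with the same ends. Choose a polarised cycle over a longer cylinder $C_{m'}$ whose middle part is $p \sqcup r$ for some $r$, flanked by two constant lines on each side. Such a cycle exists: take $r$ of class $-[p]$, and attach at both ends chains of homotopies to $\emptyset$. Let $x$ be the cycle over $C^1_{m'}$ which is the chosen cycle on leg $0$, and the chosen cycle with $p$ replaced by $q$ on leg $1$. Put
$$\kappa(w) = [x] - [f_1^*x] \in \pi_0 \overline F_1.$$

Let $\tilde x$ come from another choice, which we may take of the same length. Replacing $x$ by $x \sqcup f_1^* \tilde x$ and $\tilde x$ by $\tilde x \sqcup f_1^* x$ changes neither value of $\kappa$, and makes the middle parts isomorphic. Lemma \ref{Exchange} on leg $1$ then gives $[x] + [f_1^* \tilde x] = [\tilde x] + [f_1^* x]$. So $\kappa(w)$ does not depend on the choice.

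It follows that $\kappa$ is additive and compatible with increasing $m$. It is homotopy invariant, since the choice can be made over $X \times \Pb^1$. If $w$ is the restriction of a cycle over $C^1_m$, we may take $x$ to be the pullback of that cycle. So $\kappa \circ \mathrm{res} = 1 - f_1^*$. Independence of choices for the cover $(U_{01}, U_{01})$ gives $\mathrm{res} \circ \kappa = 1 - f_1^*$.
\end{proof}

The operator $e$ is the identity on the normalized term of degree $k \geq 2$. The skeletal filtration of $|F_\bullet|$ therefore gives the following implication.
\begin{equation}\label{Skeleton}
\begin{gathered}
\text{If $e = 0$ on $\pi_j F_k$ for all $j \le i$ and $k \geq 2$, then}\\
\text{$\cofib(\overline F_1 \to F_0) \to G$ is bijective on $\pi_j$ for $j \le i+1$.}
\end{gathered}
\end{equation}

We first apply this to the trivial cover $U_0 = U_1 = X$. Then $F_0(X) = \colim_m F(X \times I_m)$, and $\overline F_1(X)$ is a summand of $\colim_m F(X \times \Theta^1_m)$.

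\begin{prop}\label{Loops}
For every finite colimit $Y$ of schemes in $\Sc$ and every $i \geq 0$, there is a natural exact sequence
$$0 \to \pi_{i+1} F(Y) \to \pi_i \overline F_1(Y) \to \pi_i (F_0/F)(Y) \to 0.$$
\end{prop}
\begin{proof}
Here $G = F \times_H F$, and the quotient of $G$ by the diagonal is $\tau_{\geq 1} F$. By (F3), the map $F(- \times I_m)/F \to \tau_{\geq 1}F$ is null-homotopic for each $m$.

We show by induction on $i$ that $e = 0$ on $\pi_i F_k(X)$, for all $X$ and all $k \ge 2$. The case $i = 0$ is Lemma \ref{Segal}(i). If it holds up to $i$, then \eqref{Skeleton} gives an injection $\pi_{i+1} F(X) \to \pi_i \overline F_1(X)$, natural in $X$. Applied to $X \times \Theta^k_m$, it embeds $\pi_{i+1}F_k(X)$ into $\colim_n \pi_i F_k(X \times \Theta^1_n)$, on which $e = 0$.

Hence $\overline F_1 \to F_0/F \to \tau_{\geq 1} F$ is a fibre sequence of presheaves. Evaluate it on $Y$. The second map is zero on homotopy groups, and $\pi_{i+1}(\tau_{\geq 1}F)(Y) = \pi_{i+1}F(Y)$.
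\end{proof}

The last two terms of the sequence are summands of filtered colimits of groups $\pi_i F(Y \times \Theta)$, with $\Theta$ a projective curve over $\Zb$. The sequence is also compatible with multiplication by $h$. By induction on $i$ we obtain the following principle.

\begin{cor}\label{Bootstrap}
Consider a map between finite limits of values of $F$ that is built from pullbacks and multiplication by $h$. If it is bijective on $\pi_0$ after taking the product with any projective $\Zb$-scheme, then it is bijective on $\pi_i$ for all $i \geq 0$. In particular, $F \oplus F \simeq F^{\Pb^1}$, and Theorem \ref{Excision} holds for $F$. \qed
\end{cor}

Now return to a general cover, and put $F(U_\bullet) = F(U_0) \times_{F(U_{01})} F(U_1)$. Call a class in $H(C_m)$ \emph{balanced} if its restriction to $U_{01} \times I_m$ is pulled back from $U_{01}$.

\begin{prop}\label{Balanced}
There are maps $r_m \colon H(C_m) \to \pi_0 F(U_\bullet)$, natural in the cover, which identify the colimit of the groups of balanced classes with $\pi_0 F(U_\bullet)$. They are compatible with the maps from $H(X)$.
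\end{prop}
\begin{proof}
Let $\Pc_m = F(U_0) \times_{F(U_{01})} F(U_{01} \times I_m) \times_{F(U_{01})} F(U_1)$. By \eqref{Skeleton} with $i = 0$, the fibre of $F_0 \to G$ is connective, and its $\pi_0$ is $\pi_0 \overline F_1$. Compare this with the cover $(U_{01}, U_{01})$. Lemma \ref{Segal}(ii) and the five lemma show that
$$\colim_m H(C_m) \to \colim_m \pi_0 \Pc_m$$
is bijective. By (F3), the cofibre sequence
$$F(U_\bullet) \to \Pc_m \to F(U_{01} \times I_m)/F(U_{01})$$
splits naturally in the cover. So the balanced classes correspond to $\pi_0 F(U_\bullet)$, and the splitting defines $r_m$.
\end{proof}

\subsection{Descent}

\begin{thm}\label{Zariski}
The presheaf $F$ is a Zariski sheaf of connective spectra on $\Sc$.
\end{thm}
\begin{proof}
Call an open cover of $X$ \emph{good} if $\Omega^\infty F$ satisfies descent for its pullback to every $X' \in \Sc$ over $X$. By Corollary \ref{Bootstrap} and Proposition \ref{Balanced}, a cover $(U_0,U_1)$ is good if and only if, for every $X'$, the group $H(X')$ maps bijectively to the balanced classes.

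\emph{Step 1: the cover $U_0 = X_f$, $U_1 = X_g$ is good.} Such covers are stable under base change, so we may take $X' = X$. The closed sets removed to form $C_m$ satisfy $Z_0 \subset V(f)$ and $Z_1 \subset V(g)$. So Theorem \ref{MV} applies to all the gluings below.

Suppose that $\alpha \in H(X)$ vanishes on $C_m$. Glue $\alpha$ on $(X \times I_m) \setminus Z_0$ with $0$ on $(X \times I_m) \setminus Z_1$. The resulting class on $X \times I_m$ has ends $0$ and $\alpha$, so $\alpha = 0$.

Next let $w \in H(C_m)$ be balanced. Descent is trivial for the cover $(U_0, U_{01})$ of $U_0$. By Proposition \ref{Balanced}, after increasing $m$, the restriction of $w$ over $U_0$ is pulled back from a class $\alpha_0 \in H(U_0)$. Likewise the restriction over $U_1$ is pulled back from some $\alpha_1$. Glue $w$ with $\alpha_0$ on $U_0 \times I_m$, and glue the result with $\alpha_1$ on $U_1 \times I_m$. This extends $w$ to a class $\overline w$ on $X \times I_m$. By naturality, $r_m(w)$ is the image of $r_m(\overline w) \in H(X)$.

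\emph{Step 2: the cover by $X_{f_0}, \dots, X_{f_r}$ is good}, where the $f_i$ are sections of one line bundle without common zeros. We use induction on $r$. It is enough to show that the cover by $U_0 = X_{f_0}$ and $U_1 = X_{f_1} \cup \dots \cup X_{f_r}$ is good.

Let $\widetilde X$ be the blow up of $V(f_1, \dots, f_r)$. By (P2) and the projection formula, the map from $H(X')$ to the balanced classes is a retract of the corresponding map for $X' \times_X \widetilde X$. So we may replace $X$ by $\widetilde X$. The standard cover of $\Pb^{r-1}$ pulls back to a cover of $\widetilde X$, which is good by induction. On its $i$th member, $(U_0,U_1)$ is the cover defined by $f_0$ and $f_i$, which is good by Step 1. Hence $(U_0, U_1)$ is good.

Every open cover of an object of $\Sc$ is refined by one as in Step 2.
\end{proof}

\begin{thm}\label{MotivicSpectrum}
There is an oriented, $\Pb^1$-periodic $E_\infty$-ring $K \in \MS$ whose underlying sheaf has connective cover $F$. In particular $K^{2n,n}(X) \cong H(X)$ for all $n$, and $c_1(\Ls)$ corresponds to the Euler class of $\Ls$.
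\end{thm}
\begin{proof}
\emph{Step 1: periodicity.} Let $E$ be the Zariski sheafification of $F$ as a presheaf of spectra. By Theorem \ref{Zariski}, its connective cover, taken objectwise, is $F$. For a sheaf of $E$-modules $\Mc$, multiplication by $h$ gives $\beta \colon \Mc \to \Hom(\Pb^1, \Mc)$, where $\Pb^1$ is pointed. The class $h$ vanishes on both standard affine lines, so it is pulled back along the boundary map $\Pb^1 \to \Sigma \Gb_m$. Therefore
\begin{equation}\label{Bass}
\text{the map $\beta^k$ on $\pi_j \Mc(X)$ factors through $\pi_{j+k} \Mc(X \times \Gb_m^k)$.}
\end{equation}
If the values of $\Mc$ are uniformly bounded above, the telescope $\Mc[\beta^{-1}]$ is thus zero, and $\Mc$ has no nonzero maps to modules on which $\beta$ is invertible.

By Corollary \ref{Bootstrap}, $\beta \colon E \to \Hom(\Pb^1, E)$ is bijective on $\pi_j$ for $j \geq 0$, so its fibre is bounded above. It follows that $K = E[\beta^{-1}]$ has connective cover $F$, that $\beta$ is invertible on $K$, and that $E \to K$ is the localization onto such modules. This localization is symmetric monoidal and makes $\Pb^1$ invertible. So $K$ is an $E_\infty$-ring in $\Pb^1$-spectra. The cycle $V(0 \in \Ls)$, for the universal line bundle $\Ls$, restricts to the class $h$ on $\Pb^1$ and defines the orientation.

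It remains to show that $K$ sends blow up squares and Nisnevich squares to Cartesian squares. By \eqref{Bass} and periodicity, it suffices to check this on $\pi_j$ for $j \geq 0$, after products with powers of $\Gb_m$. This is a statement about $F$.

\emph{Step 2: blow ups.} By Zariski descent we may replace $\Ab^n$ by $\Pb^n$. The blow up of a point of $\Pb^n$ is a $\Pb^1$-bundle over $\Pb^{n-1}$, and the exceptional divisor is a section. Let $x$ and $y$ be the pullbacks of the hyperplane classes of $\Pb^n$ and $\Pb^{n-1}$. By the projective bundle formula, the kernel of the restriction in $H$ to the exceptional divisor has the basis $xy^i$, $0 \le i < n$. The two line bundles agree on a hyperplane missing the point, so $xy^i = x^{i+1}$. This is excision for $H$, and Corollary \ref{Bootstrap} gives it for $F$.

\emph{Step 3: Nisnevich descent.} By \cite[Proposition 2.3.2]{AHW}, it suffices to consider an \'etale map $p \colon X' \to X$ of affine schemes that is an isomorphism over $Z = V(g)$, where $g$ is a function. Write $F_Z$ for $F$ with supports. We must show that $p^* \colon F_Z(X) \to F_Z(X')$ is bijective on $\pi_j$, $j \geq 0$.

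The question for $K$ is Zariski-local on $X$, and we may shrink $X$ and $X'$ around $Z$. So we may assume that $X'$ is open in $V(\chi) \subset X \times \Ab^1$, where $\chi$ is a monic polynomial with $\chi(0) \in (g)$ and $\chi'(0)$ invertible, and that $Z = Z \times 0$. Polarised cycles push forward along the finite quasi-smooth map $V(\chi) \to X$, hence so does $F$. Combined with Zariski excision, this gives
$$\mathrm{tr} \colon \pi_j F_Z(X') \cong \pi_j F_{Z \times 0}(V(\chi)) \to \pi_j F_Z(X).$$
The diagonal copy of $X'$ is open and closed in $X' \times_X V(\chi)$ and contains the support. By base change, $p^* \mathrm{tr} = \mathrm{id}$.

Let $\alpha \in \pi_j F_Z(X)$. Perform the construction of $\mathrm{tr}\, p^* \alpha$ for the universal monic polynomial of the same degree with invertible linear coefficient and constant term $gt$. This gives a class $\alpha(t) \in \pi_j F_Z(Y \times \Ab^1)$, where $Y$ is the $X$-scheme of the other coefficients. For $t = 0$ the root $0$ is a section, so $\alpha(0) = \alpha$. Excision for $F$ says that $F_Z(Y\langle \Ab^1 \rangle) \simeq F_Z(Y)$. As $F$ is finitary, $\alpha(g^N t) = \alpha$ for some $N$. Thus $\mathrm{tr}\, p^* \alpha = \alpha$ whenever $\chi(0) \in (g^{N+1})$. By Newton's method we can achieve this by translating the variable by an element of $(g)$ and shrinking $X$ around $Z$, which does not change $\mathrm{tr}$.
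\end{proof}

\section{Comparison with $\MGL$}\label{ComparisonSect}

Write $M(-) = \bigoplus_n \MGL^{2n,n}(-)$. On compact objects this is represented by the periodic spectrum $\bigoplus_n \Sigma^{2n,n}\MGL$. By (M3) and Theorem \ref{MotivicSpectrum} there is a ring map $\MGL \to K$ preserving orientations. Composing with the forgetful map $H \to \PCob$, we obtain a natural ring homomorphism
$$\psi \colon M(X) \to \PCob(X)$$
which preserves Chern classes. In this section we construct its inverse.

\subsection{Fundamental classes}

A \emph{pair} $(\Xc, \Zc)$ is a sheaf $\Xc$ on $\Sc_0$ with a representable quasi-smooth closed immersion $\Zc \to \Xc$ of codimension $c > 0$. Equivalently, it is a map from $\Xc$ to the sheaf $\Vc$ classifying such immersions. Call a pair \emph{admissible} if it is obtained by colimits over $\Vc$ from open subschemes of the pairs $(\Ab^n, \Ab^{n-c})$. Since colimits are universal, the blow up squares of an admissible pair $(\Xc,\Zc)$ and of $(\Xc \times \Pb^1, \Zc \times 0)$ are pushouts in $\Tc$.

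\begin{lem}\label{Admissible}
The universal pair $\Vc$ is admissible. So are the universal pairs equipped with any one of the following: a decomposition $\Zc = \Zc' \sqcup \Zc''$; a line bundle on $\Xc$; a morphism $\Zc \to \Pb^b$; a presentation of $\Zc$ as the vanishing locus of a section of a rank $c$ bundle.
\end{lem}
\begin{proof}
The pair $(\Ab^c, 0)$ defines a locally surjective map $\Ab^c \to \Vc$. Its base change to a pair $(X,Z)$ is open in the sheaf of sections of $I_Z^{\oplus c}$. On an affine $X$, the ideal $I_Z$ is a finite complex of vector bundles in non-negative homological degrees. By the Dold--Kan correspondence, its sheaf of sections is the realization of a simplicial vector bundle. So all terms of the \v Cech nerve of $\Ab^c \to \Vc$ are admissible, and hence so is $\Vc$.

For a morphism to $\Pb^b$, use the cover by copies of $\Ab^c \times \Ab^b$. Its base changes are open in torsors under the sections of $I_Z^{\oplus c+b}$, and the same argument applies. The other three pairs are an open subsheaf of $\Vc \times \Vc$, the product $\Vc \times \mathrm B\Gb_m$, and $\Ab^c/\mathrm{GL}_c$.
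\end{proof}

Let $E$ be an oriented ring spectrum. There is a unique linear pushforward $p_!$ along $p \colon \Pb^b \to \Spec\, \Zb$ such that $(p \times \mathrm{id})_!(\Delta) = 1$. Here $\Delta$ is the top Chern class of the standard bundle on $\Pb^b \times \Pb^b$ that has a section cutting out the diagonal. Indeed, the matrix of $\Delta$ in powers of the hyperplane classes is triangular with units on the antidiagonal. For $E = K$, uniqueness shows that $p_!$ is the geometric pushforward on $H$.

\begin{prop}\label{Fundamental}
There are classes $\cl(\Zc) \in E^{2c,c}(\Xc)$, natural in pairs, with the following properties.
\begin{enumerate}[(i)]
\item If $\Zc$ is the vanishing locus of a section of a bundle $\Ec$, then $\cl(\Zc) = c_c(\Ec)$. This property characterizes the natural classes $\cl$.
\item $\cl(\Zc' \sqcup \Zc'') = \cl(\Zc') + \cl(\Zc'')$.
\item $\cl(\Zc \cap V(0 \in \Ls)) = c_1(\Ls)\, \cl(\Zc)$ for a line bundle $\Ls$ on $\Xc$.
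\item $p_!\, \cl(\Zc \subset \Xc \times \Pb^b) = \cl(\Zc \subset \Xc)$ for any morphism $\Zc \to \Pb^b$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $(\Xc, \Zc)$ be admissible, with normal bundle $\Nc$. Let $B$ be the blow up of $\Xc \times \Pb^1$ along $\Zc \times 0$, with exceptional divisor $D = \Pb(\Nc \oplus \Oc)$. Let $B_0$ be the strict transform of $\Xc \times 0$. The two blow up squares give a cofibre sequence
$$\Th(\Nc) \to B/B_0 \to (\Xc \times \Pb^1)/(\Xc \times 0).$$
By (M1), the inclusion of the fibre over $\infty$ lifts naturally to a map $\gys \colon \Xc_+ \to \Th(\Nc)$. The cohomology of $\Th(\Nc)$ embeds in that of $D$. Hence
\begin{equation}\label{Specialization}
u|_{\Xc \times \infty} = \gys^*(u|_D) \quad \text{for every class $u$ on $B$ with $u|_{B_0} = 0$.}
\end{equation}
Define $\cl(\Zc) = \gys^* c_c(\Nc(1))$ on $\Vc$, and by pullback in general. For the universal vanishing locus, \eqref{Specialization} with $u = c_c(\Ec(-D))$ gives the formula in (i). In particular $\cl(\emptyset) = 0$.

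For each remaining assertion, take the corresponding universal pair of Lemma \ref{Admissible}. Let $u$ be the difference of the two sides, evaluated on the pair $(B, \Zc \times \Pb^1)$. This pair is empty over $B_0$, so $u|_{B_0} = 0$. Over $D$ it is the zero section of $\Pb(\Nc \oplus \Oc)$, which is the vanishing locus of a section of $\Nc(1)$. There uniqueness and (ii) follow from (i), and (iii) follows from (i) and the Whitney formula. In (iv), the class over $D \times \Pb^b$ is $c_c(\Nc(1))$ times a pullback of $\Delta$, and $p_!$ sends it to $c_c(\Nc(1))$. So $u|_D = 0$ in every case, and \eqref{Specialization} concludes.
\end{proof}

\begin{cor}\label{Phi}
The formula $\varphi[Z] = p_!\, \cl(Z \subset X \times \Pb^a)$ defines a natural graded homomorphism $\varphi \colon \PCob(X) \to M(X)$. It satisfies $\varphi(1) = 1$, it commutes with multiplication by first Chern classes, and $\psi\varphi = \mathrm{id}$.
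\end{cor}
\begin{proof}
Two embeddings of $Z$ are compared through their product, using (iv). So $\varphi[Z]$ does not depend on the embedding. It is additive by (ii), and homotopy invariant by naturality and (M1). By Proposition \ref{Naive} it is well defined on $\PCob(X)$. The next two assertions follow from (iv) and (iii).

A quasi-smooth closed subscheme with the trivial polarisation is a polarised cycle. This gives a map $\Vc \to Q$, and so a natural class in $K$-cohomology. It satisfies (i): by (M2) this can be checked on the vector bundles over Grassmannians, where it is (P1). (To see that (M2) applies to $\Ab^c/\mathrm{GL}_c$, use \eqref{Specialization}, which reduces the question to $\Pb(\Nc \oplus \Oc)$ over $\BGL_c$.) So this class is $\cl$ for $K$. The map $\MGL \to K$ preserves $\cl$ and $p_!$, whence $\psi\varphi[Z] = [Z]$.
\end{proof}

\subsection{Operations on singular schemes}

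The following theorem will be applied to $\varphi\psi$.

\begin{thm}\label{Rigidity}
Let $\theta$ be a natural additive endomorphism of the functor $M$ on $\Sc_0$. If $\theta(1) = 1$ and $\theta$ commutes with multiplication by first Chern classes, then $\theta = \mathrm{id}$.
\end{thm}

We will extend $\theta$ to a map of motivic spectra. Call a sheaf of spaces \emph{finite} if it is a retract of a finite colimit of affine schemes. Every object of $\Sc_0$ is finite.

\begin{lem}\label{FiniteSheaves}
For a finite sheaf $Y$, the map $M(Y) \to \lim_{X \to Y} M(X)$ is bijective, where $X$ ranges over $\Sc_0$.
\end{lem}
\begin{proof}
We may ignore retracts, and by \cite[4.2.3.16]{HTT} assume that $Y$ is the colimit of a diagram of affine schemes indexed by a finite poset with $n$ elements. To a nonempty subset of the poset, assign the scheme at its least element if the subset is a chain, and $\emptyset$ otherwise. This presents $Y$ as the colimit of a punctured $n$-cube $Y_\bullet$.

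For $n > 1$, such a colimit is the pushout of a span of colimits of three punctured $(n-1)$-cubes: the constant cube on $Y_{\{1\}}$, the cube $(Y_{T \cup \{1\}})_T$, and the cube $(Y_T)_T$, where $\emptyset \ne T \subset \{2, \dots, n\}$. So $Y$ is an iterated pushout, functorially in the cube. Let $Y^+$ be obtained by replacing each pushout $A \sqcup_B C$ in this recursion by
$$A \sqcup_{B \times 0} (B \times \Pb^1) \sqcup_{B \times \infty} C.$$
This makes sense for any punctured cube of sheaves, and it commutes with base change on $Y$. By (M1), the projection $Y^+ \to Y$ has a section $s$ in $\MS$, natural in the cube.

If instead we form these pushouts as schemes \cite{Fe}, we obtain a scheme $|Y|$ that is affine over $(\Pb^1)^{n-1}$, with a map $Y^+ \to |Y|$. Each pushout of schemes is covered by the complement of $C$, which maps to $A$, and the complement of $A$, which maps to $C$. Their intersection is $B \times \Gb_m$. So the projection factors as $Y^+ \to |Y| \to Y$. Since $Y$ is finitary, we may replace $|Y|$ by an approximation in $\Sc_0$. This proves injectivity.

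Let $(w_X)$ be an element of the limit, and put $w = s^*(w_{|Y|}|_{Y^+}) \in M(Y)$. Given $X \to Y$, let $X^+ = Y^+ \times_Y X$. The pullbacks of $w_{|Y|}$ and $w_X$ to $X^+$ agree on every scheme mapping to $X^+$. By injectivity, they agree on every finite sheaf mapping to $X^+$. As $X$ is compact in $\MS$, the section $s \colon X_+ \to X^+_+$ factors through such a sheaf. Pulling back along $s$ gives $w|_X = w_X$.
\end{proof}

Let $\Tel$ be the limit of the tower $\cdots \to \Tc \to \Tc$ whose maps are $\Hom(\Pb^1,-)$.

\begin{lem}\label{Telescope}
The forgetful functor $\MS \to \Tel$ is fully faithful.
\end{lem}
\begin{proof}
The monoid $\mathrm{Fin}$ of finite sets and bijections acts on $\Tc$ through powers of $\Hom(\Pb^1,-)$. For a space $N$ with an action of $\mathrm{Fin}$, consider the limit of $\Tc$ over the action category $N/\!/\mathrm{Fin}$. For the telescope $N = \Zb \times B\Sigma_\infty$ this limit is $\Tel$. For the group completion $N' = \mathrm{Fin}^\gp$ it is $\MS$ \cite[Section 2.1]{Ro}.

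By the group completion theorem \cite{McS}, $N \to N'$ is acyclic. So $\pi \colon N/\!/\mathrm{Fin} \to N'/\!/\mathrm{Fin}$ is a left fibration with acyclic fibres, and left Kan extension along $\pi$ preserves the constant diagram on the sphere spectrum. By adjunction, $\lim \pi^*D \simeq \lim D$ for every diagram of spectra $D$. Apply this to the diagram of mapping spectra between two objects of $\MS$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Rigidity}]
By Lemma \ref{FiniteSheaves}, $\theta$ extends uniquely to a natural endomorphism of $M$ on finite sheaves, and hence to the reduced cohomology of pointed finite sheaves. The extension commutes with multiplication by first Chern classes, since this can be tested on schemes.

We next extend $\theta$ to finite presheaves of spectra $L$ on affine schemes. Let $u$ be the first Chern class of the line bundle classified by $\Sigma\Gb_m \to \mathrm B\Gb_m$. Its pullback along $\Pb^1 \to \Sigma\Gb_m$ is the periodicity class $h$. So this pullback gives a natural retraction $\rho$ of the map
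$$u \colon M(L) \to M(L \wedge \Sigma\Gb_m).$$
For large $a$, the object $L \wedge (\Sigma\Gb_m)^{\wedge a}$ is the suspension spectrum of a pointed finite presheaf. Put $\theta(x) = \rho^a\theta(xu^a)$. This does not change when $a$ increases, because $\theta$ commutes with $u$. Every map of finite presheaves of spectra comes from an unstable map after enough suspensions. So the extension is well defined and natural. It commutes with multiplication by $h$.

The category $\Tc$ is the localization of presheaves of spectra on affine schemes at a set of maps between finite objects. Its compact objects therefore form the idempotent completion of a Verdier quotient of the finite presheaves, and $\theta$ descends to them. Since $\theta$ commutes with $h$, it defines an endomorphism of the restriction of the periodic cobordism spectrum to the compact objects of $\Tel$.

These compact objects form a countable category, because $\Sc_0$ is countable. By Brown--Adams representability \cite[Theorem 5.1]{Ne}, the endomorphism is induced by a map $\hat\theta$ in $\Tel$. By Lemma \ref{Telescope}, $\hat\theta$ is a map in $\MS$.

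Let $x \in \MGL^{2n,n}(X)$. By (M3) and compactness, $x$ is the pullback, along a map in $\MS$, of the Thom class of a vector bundle $\Ec$ over a finite sheaf $Y$, suitably desuspended. The cohomology of $\Th(\Ec)$ embeds in that of $\Pb(\Ec \oplus \Oc)$. On each scheme mapping to $\Pb(\Ec \oplus \Oc)$, the Thom class is an integral polynomial in Chern classes, which $\theta$ fixes by the splitting principle. So $\hat\theta$ fixes the Thom class, and therefore it fixes $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
It suffices to treat $X \in \Sc_0$. By Corollary \ref{Phi}, we have $\psi\varphi = \mathrm{id}$, and $\varphi\psi$ satisfies the hypotheses of Theorem \ref{Rigidity}. So $\varphi$ and $\psi$ are inverse. The map $\varphi$ is graded, and $\psi$ is a ring homomorphism preserving Chern classes.
\end{proof}

\section{Applications}\label{ApplicationsSect}

Theorem \ref{Main} lets each theory use what is known about the other. In one direction, it gives cycles for $\MGL$.

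\begin{cor}
Let $X \in \Sc$.
\begin{enumerate}[(i)]
\item The group $\MGL^{2n,n}(X)$ is the set of projective quasi-smooth $X$-schemes of relative virtual dimension $-n$, modulo chains of deformations over $\Pb^1$. It is the same for the Zariski-local and the Nisnevich-local spectrum.
\item The rings $\MGL^{2*,*}$ have functorial pushforwards along all projective quasi-smooth morphisms. On quasi-projective schemes over a Noetherian ring of finite Krull dimension, they form the universal oriented cohomology theory in the sense of \cite[Definition 3.6]{An1}.
\item The Chow ring $\Zb_a \otimes_{\mathbb L} \PCob^*(X)$ of \cite{An1} is $\Zb_a \otimes_{\mathbb L} \MGL^{2*,*}(X)$.
\end{enumerate}
\end{cor}
\begin{proof}
Combine Theorem \ref{Main} with Proposition \ref{Naive} and \cite[Theorem 3.11]{An1}.
\end{proof}

In the other direction, it gives long exact sequences for precobordism.

\begin{cor}
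Let $X' \to X$ be an \'etale morphism in $\Sc$ that is an isomorphism over the complement of an open subscheme $U$, and put $U' = U \times_X X'$. There is an exact sequence
$$\MGL^{2n-1,n}(U') \to \PCob^n(X) \to \PCob^n(U) \oplus \PCob^n(X') \to \PCob^n(U') \to \MGL^{2n+1,n}(X).$$
In particular, a class on $U$ extends to $X$ if and only if its pullback to $U'$ extends to $X'$. \qed
\end{cor}

Finally, in \cite{An2} algebraic cobordism is defined by imposing on bivariant precobordism the relations that express a simple normal crossing divisor through its strata. These relations already hold, so Theorem \ref{Main} applies to that theory as well. They follow, by induction on the number of components counted with multiplicity, from the next formula. We write $x +_\Omega y = \sum a_{ij}x^iy^j$ for the formal group law.

\begin{prop}
Let $W$ be quasi-projective and quasi-smooth over the base ring. Let $A = V(a)$ and $B = V(b)$ be virtual divisors on $W$, with line bundles $\Ls_1$ and $\Ls_2$. In the bivariant precobordism group of $V(ab)$ over the base, we have
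$$[V(ab)] = [A] + [B] + \sum_{i,j \geq 1} a_{ij}\, c_1(\Ls_1)^{i-1} c_1(\Ls_2)^{j-1} [A \cap B].$$
\end{prop}
\begin{proof}
Steps 1 and 2 of Lemma \ref{Nodes} are equivariant for independent scalings of $a$ and $b$, so they do not need $\Ls_1 \otimes \Ls_2$ to be trivial. They give
$$[V(ab)] = [V(a,bu)] + [V(av,b)] - [P].$$
The scheme $V(a,bu)$ is the vanishing locus of $bu$ on a $\Pb^1$-bundle over $A$, and $V(u)$ is a section of this bundle. By the formal group law, its class is $[A]$ plus the pushforward from $P$ of a universal power series in Euler classes. The same holds for $V(av,b)$ and $B$.

By \cite[Lemmas 3.1 and 3.2]{An1}, the total contribution of $P$ is therefore $\kappa(c_1(\Ls_1), c_1(\Ls_2))[A \cap B]$, for a universal power series $\kappa$. Take $W = \Pb^n \times \Pb^n$ with $n$ large and push forward to $W$. This gives $xy\,\kappa(x,y) = (x +_\Omega y) - x - y$.
\end{proof}

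\end{document}
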